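\documentclass{amsart}
\usepackage{a4wide,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title[Periodic apartments]{Periodic apartments in hyperbolic buildings and\\ surface subgroups of cocompact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a cocompact lattice of a building whose Weyl group $W$ is Gromov hyperbolic. We prove that every finite piece of an apartment lies in an apartment with cocompact stabilizer in $\Gamma$, and that $\Gamma$ contains a finite index subgroup of $W$. It follows that a cocompact lattice of a building of arbitrary type is virtually free or contains a closed surface group. This settles Gromov's surface subgroup question for lattices of buildings.
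\end{abstract}
\keywords{Building, Coxeter group, periodic apartment, surface subgroup, Markov field.}
\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system of finite rank and let $X$ be a building of type $(W,S)$, viewed as a set of chambers. All panels are assumed finite, but $X$ need not be thick. A group $\Gamma$ acting on $X$ by automorphisms is a \textbf{cocompact lattice} if it has finite chamber stabilizers and finitely many orbits of chambers. An apartment is \textbf{periodic} if its stabilizer in $\Gamma$ has finitely many orbits on its chambers.

The large scale geometry of $\Gamma$ is governed by $W$. Every flat of $X$ lies in an apartment, and $\Gamma$ is Gromov hyperbolic exactly when $W$ is \cite{CH}. Caprace \cite{Cap} showed that if $W$ has isolated flats, then $\Gamma$ is hyperbolic relative to lattices of Euclidean sub-buildings. One may ask whether $W$ is also visible algebraically, among the subgroups of $\Gamma$. For Euclidean buildings this is the flat closing problem, and periodic apartments are known to exist (see \cite{BB} in dimension two and \cite{CC} in general). We solve the problem in the hyperbolic case.

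\begin{thmintro}\label{thm:main}
Let $\Gamma$ be a cocompact lattice of a building $X$ whose Weyl group $W$ is Gromov hyperbolic. Then every finite subset of an apartment of $X$ is contained in a periodic apartment. Moreover, $\Gamma$ has a quasi-convex subgroup isomorphic to a finite index subgroup of $W$.
\end{thmintro}

There is no restriction on the dimension or the thickness, and $\Gamma$ is not assumed to be residually finite or virtually torsion-free. Passing to residues gives information on buildings of all types:

\begin{corintro}\label{cor:parabolic}
Let $\Gamma$ be a cocompact lattice of a building of arbitrary type $(W,S)$, and let $J\subset S$ be such that $W_J=\langle J\rangle$ is Gromov hyperbolic. Then a finite index subgroup of $W_J$ embeds in $\Gamma$ without distortion. In particular, if $W_J$ is a cocompact reflection group of $\mathbb H^n$, then $\Gamma$ contains the fundamental group of a closed hyperbolic $n$-manifold.
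\end{corintro}

By a \textbf{surface group} we mean the fundamental group of a closed orientable surface of genus at least~$1$. Gromov asked whether every one-ended hyperbolic group contains a surface group \cite[Question~1.6]{Bes}. Positive answers are known, among other cases, for closed hyperbolic $3$-manifold groups \cite{KM}, random groups \cite{CW} and graphs of free groups with cyclic edge groups \cite{Wil}. We obtain a positive answer for all cocompact lattices of buildings:

\begin{thmintro}\label{thm:surface}
A cocompact lattice $\Gamma$ of a building of arbitrary type is virtually free or contains a surface group. If $\Gamma$ is Gromov hyperbolic and not virtually free, then it contains a quasi-convex surface group of genus at least~$2$.
\end{thmintro}

For thin buildings, that is for Coxeter groups, the first assertion is due to Gordon, Long and Reid \cite{GLR}, and we reuse their analysis of diagrams. Cocompact lattices of hyperbolic right-angled buildings are commensurable with graph products \cite{She}, whose surface subgroups were studied by Kim \cite{Kim}; see also \cite{FT}. The problem was open already for Fuchsian buildings with triangular chambers. Kangaslampi and Vdovina \cite{KV} searched by computer for periodic apartments of genus~$2$ in the smallest buildings of type $(4,4,4)$, and found that most of their lattices have none. Those particular groups are virtually special \cite{Ash}. However, if $W$ is $2$-spherical, which is the case singled out in \cite{Cap}, and if the thickness is large, then $\Gamma$ has property~(T) \cite{DJ} and cannot be cubulated.

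Our proof uses the walls and finite quotients of $W$ rather than those of $\Gamma$. Parametrized apartments modulo $\Gamma$ are encoded by a subshift of finite type over $W$, in which we must find a finite orbit. The subshift carries a natural invariant measure with strong conditional independence properties. We call such measures \textbf{Markov fields} (see Section~\ref{sec:fields}) and prove a closing theorem for them:

\begin{thmintro}\label{thm:closing}
Let $W$ be a Gromov hyperbolic Coxeter group and $\mu$ be a Markov $W$-field. For each $K$, there is a finitely supported $W$-invariant probability measure which has exactly the same marginals as $\mu$ on all sets of diameter at most $K$.
\end{thmintro}

For free groups, finite orbits are obtained from an invariant measure by matching local patterns along edges; see Bowen \cite{Bow}. The idea of using an invariant measure to solve gluing equations along a hierarchy of walls is Agol's \cite{Ago}. The difficulty here is that periodic patterns on the two sides of an infinite wall must agree along the entire wall, which local statistics do not guarantee. We therefore make one side periodic first, graft its patterns onto the measure on the other side, and show that the result is again a Markov field (Proposition~\ref{prop:graft}). This allows an induction.

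\begin{rem}
The grafting step uses that disjoint walls diverge, which fails in a flat. We do not know whether Theorem~\ref{thm:main} extends to all Coxeter groups with isolated flats.
\end{rem}

\section{On walls of hyperbolic Coxeter groups}

We identify $W$ with the vertex set of its Cayley graph, with word metric $d$. The closed $r$-neighbourhood of a set $D$ is denoted by $\N_r(D)$. Each reflection has a \textbf{wall}, which divides $W$ into two \textbf{roots}. A wall \textbf{cuts} a set $C$ if it separates two elements of $C$, and $\M(C)$ is the set of such walls. A set is \textbf{convex} if it contains all geodesics between its elements. A \textbf{polygon} is a coset of a finite group $\langle s,t\rangle$ with $s\neq t$ in $S$. We use the following standard facts \cite{AB,Dav}.
\begin{itemize}
\item The convex sets are the intersections of roots. Hence $\M(\conv C)=\M(C)$, and finite sets have finite convex hulls.
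\item Two distinct walls \textbf{cross}, meaning that all four intersections of their roots are non-empty, if and only if the product of their reflections has finite order.
\item A closed path in a convex set $C$ can be contracted using backtracks and polygons contained in $C$. Indeed, two geodesics with the same ends differ by braid moves.
\end{itemize}

From now on, and until Section~\ref{sec:surface}, \emph{the group $W$ is Gromov hyperbolic}. We write $O(1)$ for a quantity bounded in terms of $(W,S)$.

A non-empty set $D$ is \textbf{$\lambda$-quasi-convex} if all geodesics between its elements lie in $\N_\lambda(D)$. Fix an integer $\kappa\geq1$ such that each side of a geodesic quadrilateral lies within $\kappa-1$ of the other three. If $D$ is $r$-quasi-convex, then $\N_r(D)$ is $\kappa$-quasi-convex. Let $\pi_D(z)$ be the set of points of $D$ nearest to $z$. The next lemma is classical (see \cite[Ch.~10]{CDP}).

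\begin{lem}\label{lem:proj}
For each $\lambda$ there is $c(\lambda)\geq 1$ such that the following hold for all $\lambda$-quasi-convex sets $D\subset D'$.
\begin{itemize}
\item[(i)] Let $p\in\pi_D(z)$ and $p'\in\pi_D(z')$. If $d(p,p')>c(\lambda)$, then every geodesic from $z$ to $z'$ passes within $c(\lambda)$ of both $p$ and $p'$, and
$$d(z,z')\geq d(z,p)+d(p,p')+d(p',z')-c(\lambda).$$
In particular, $d(p,p')\leq d(z,z')+c(\lambda)$ in all cases.
\item[(ii)] The set $\pi_D(z)\cup\pi_D(\pi_{D'}(z))$ has diameter at most $c(\lambda)$.\qed
\end{itemize}
\end{lem}

We set $c=c(\kappa)$.

Fix a torsion-free normal subgroup $G_0$ of finite index in $W$. If $r$ is a reflection and $g\in G_0$, then $r\,grg\inv\in G_0$. Hence no two walls in the same $G_0$-orbit cross. Let $\M_1,\dots,\M_n$ be the $G_0$-orbits of walls. A \textbf{$k$-block} is a maximal subset of $W$ which is cut by no wall of $\M_{k+1}\cup\dots\cup\M_n$. The $k$-blocks form a $G_0$-invariant partition of $W$ into convex sets. The $0$-blocks are points, and the only $n$-block is $W$.

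Let $Z$ be a $k$-block with $k\geq1$. Since the walls of $\M_k$ do not cross, the $(k-1)$-blocks contained in $Z$ are the vertices of a tree $T_Z$, whose edges correspond to the walls of $\M_k$ cutting $Z$. For adjacent vertices $a,b$ of $T_Z$, the \textbf{face} $F(a,b)$ is the set of elements of $a$ adjacent to an element of $b$.

\begin{lem}\label{lem:faces}
Faces are $\kappa$-quasi-convex. If $F,F'$ are faces associated with distinct edges of $T_Z$, then $\diam(\N_r(F)\cap\N_r(F'))$ is bounded in terms of $r$ and $(W,S)$, and $\diam\pi_F(F')=O(1)$.
\end{lem}
\begin{proof}
A geodesic between two points of $F(a,b)$ lies in $a$, and within $\kappa$ of a geodesic contained in $b$. A geodesic from a point of $a$ to a point of $b$ meets $F(a,b)$. This proves the first assertion.

Let $t,t'$ be the reflections in the two walls. The element $tt'$ has infinite order, so it generates a finite index subgroup of its centralizer. Since $t$ inverts it, the centralizer of $\langle t,t'\rangle$ is finite. For $w\in\N_r(F)\cap\N_r(F')$, the elements $w\inv tw$ and $w\inv t'w$ have length at most $2r+1$. The set of all $w$ with the latter property is a finite union of cosets of that centralizer. It is non-empty for only finitely many conjugacy classes of pairs $(t,t')$, so its diameter is uniformly bounded. Finally, by Lemma~\ref{lem:proj}(i), two points of $\pi_F(F')$ at distance greater than $c$ both lie in $F\cap\N_{c+\kappa}(F')$.
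\end{proof}

We shall also need the theorem of Haglund and Wise \cite{HW} that quasi-convex subgroups of a hyperbolic Coxeter group are separable, in the following form.

\begin{lem}\label{lem:sep}
Let $H<W$ stabilize a convex set and have finitely many orbits on it. For each finite index subgroup $H'<H$, there is a finite index normal subgroup of $W$ whose intersection with $H$ lies in $H'$.
\end{lem}
\begin{proof}
The group $H'$ is quasi-convex. Separate it from representatives of its finitely many non-trivial cosets in $H$, and take a normal core.
\end{proof}

\section{On Markov fields}\label{sec:fields}

\subsection{Screens and models}

Let $G<W$ be any subgroup. A \textbf{$G$-field} consists of:
\begin{itemize}
\item a $G$-set $I$ of \textbf{sites}, with an equivariant finite-to-one map $I\to W$;
\item finite sets $A_i$ of \textbf{letters} for $i\in I$, with a $G$-action on $\bigsqcup A_i$ covering the action on $I$;
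\item a $G$-invariant probability measure $\mu$ on $\prod_{i\in I}A_i$ which gives rational mass to all cylinder sets.
\end{itemize}
Distances and projections of sites are those of their images in $W$, and $I(D)$ is the set of sites lying over $D\subset W$. We write $x$ for the random configuration and $x_Y$ for its restriction to $Y\subset I$.

A \textbf{screening rule} with constants $(\lambda,R)$ assigns, $G$-equivariantly, a set $D^\sharp\subset I$ to each $\lambda$-quasi-convex set $D\subset W$, subject to the following conditions.
\begin{description}
\item[(M1)] $I(D)\subset D^\sharp\subset I(\N_R(D))$.
\item[(M2)] If $i\in D^\sharp$ and $D'$ is a $\lambda$-quasi-convex set containing $D\cap\N_R(i)$, then $i\in (D')^\sharp$.
\item[(M3)] For finite $Y\subset I$, the conditional law of $x_Y$ given $x_{D^\sharp}$ depends only on the letters at those sites of $D^\sharp$ which lie within $R$ of $\pi_D(Y)$.
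\item[(M4)] For finite $Y,Y'\subset I$ with $d(\pi_D(Y),\pi_D(Y'))>R$, the variables $x_Y$ and $x_{Y'}$ are conditionally independent given $x_{D^\sharp}$.
\end{description}
By (M2), the map $D\mapsto D^\sharp$ preserves inclusions. The field is \textbf{Markov} if it has a screening rule with $\lambda=\kappa$. A Markov $G$-field is also a Markov $H$-field for each $H<G$.

Given such a rule and $r\geq\kappa$, the \textbf{thickened rule} $D\mapsto\N_r(D)^\sharp$ is a screening rule with $\lambda=r$. Its second constant depends only on $r$, $R$ and $(W,S)$, because $\pi_{\N_r(D)}(z)$ lies within $r$ of $\pi_D(z)$.

Let $Z\subset W$ be convex. A \textbf{$K$-model} of $\mu$ over $Z$ is a non-empty finite set $\Omega$, together with a configuration $(\omega_i)$ on $I(\N_K(Z))$ for each $\omega\in\Omega$, such that the following holds: if $\omega$ is uniformly distributed in $\Omega$ and $Y\subset I(\N_K(Z))$ has diameter at most $K$, then $\omega_Y$ has the same law as $x_Y$. In particular, every $\omega$ satisfies each almost sure constraint of $\mu$ on such a set $Y$. If $G$ stabilizes $Z$, the model is \textbf{$G$-equivariant} if $\Omega$ is a $G$-set and the map from $\Omega$ to configurations is equivariant.

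\begin{lem}\label{lem:positive}
Consider a screening rule with constants $(\lambda,R)$, where $\lambda\geq\kappa$, and a $K$-model $\Omega$ over $Z$, where $K\geq 6R+2$. Let $D\subset Z$ be $\lambda$-quasi-convex. Then $\mu(x_Q=\omega_Q)>0$ for all $\omega\in\Omega$ and all finite $Q\subset D^\sharp$.
\end{lem}
\begin{proof}
Enumerate $Z$ as $z_1,z_2,\dots$ by increasing distance from $z_1$. The set $D_m=\{z_1,\dots,z_m\}$ is a union of geodesics issuing from $z_1$, hence is $\kappa$-quasi-convex. By (M2) we have $Q\subset D_m^\sharp$ for some $m$. It suffices to show, by induction on $m$, that the restriction of $\omega$ to $D_m^\sharp$ has positive probability. For $m=1$ this holds since $\diam D_1^\sharp\leq 2R$.

By (M2), the set $Y=D_{m+1}^\sharp\setminus D_m^\sharp$ lies within $R$ of $z_{m+1}$, which is adjacent to $D_m$. So the set $U$ of sites of $D_m^\sharp$ within $R$ of $\pi_{D_m}(Y)$ lies within $3R+1$ of $z_{m+1}$. By (M3), the probability that $x_Y=\omega_Y$, given that $x$ and $\omega$ agree on $D_m^\sharp$, equals $\mu(x_Y=\omega_Y\mid x_U=\omega_U)$. This is positive because $\diam(Y\cup U)\leq K$.
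\end{proof}

\subsection{Grafting models onto a field}

Let $Z$ be a $k$-block with $k\geq1$, let $b$ be a vertex of $T_Z$, and let $G<G_0$ stabilize $b$. We denote the neighbours of $b$ in $T_Z$ by $j,j',\dots$, and set $F_j=F(j,b)\subset j$.

\begin{prop}\label{prop:graft}
Let $\mu$ be a Markov $G$-field and $L\geq0$. There is $L^*\geq L$, depending only on $(W,S)$, $L$ and the constants of a screening rule for $\mu$, with the following property.

Suppose given an $L^*$-model $\Omega_j$ of $\mu$ over each neighbour $j$, and an action of $G$ on $\bigsqcup\Omega_j$ compatible with its actions on neighbours and configurations. Add to $I$ a \textbf{new site} $(j,v)$ over $v$, with set of letters $\Omega_j$, for each $j$ and each $v\in F_j$. Then there is a Markov $G$-field $\mu'$ on the enlarged set of sites such that:
\begin{itemize}
\item[(i)] $\mu'$ and $\mu$ have the same marginal on each $Y\subset I$ of diameter at most $L$;
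\item[(ii)] almost surely the letter at $(j,v)$ does not depend on $v$, and this \textbf{label} $\eta_j$ is uniformly distributed in $\Omega_j$;
\item[(iii)] almost surely $x_i=(\eta_j)_i$ for all $j$ and all $i\in I(\N_L(F_j))$.
\end{itemize}
\end{prop}

\begin{proof}
Set $\pi_j=\pi_{F_j}$ and $r=c+\kappa$. For a $\kappa$-quasi-convex set $D$, define
$$J(D)=\{j\mid d(D,F_j)\leq r\},\qquad D^+=D\cup\bigcup_{j\in J(D)}F_j.$$
The set $D^+$ is $\lambda$-quasi-convex for some $\lambda=O(1)$ with $\lambda\geq\kappa$. By thickening, we obtain a screening rule for $\mu$ with constants $(\lambda,R)$ such that $\Sigma_j=F_j^\sharp$ contains $I(\N_L(F_j))$. In this proof, \emph{bounded} means bounded in terms of $(W,S)$, $L$ and $R$. No such bound involves $L^*$, and we take $L^*\geq 6R+2$ large compared with the finitely many bounds that occur.

\medskip\noindent\emph{Step 1: four geometric observations.} In (b)--(d), the set $D$ is $\kappa$-quasi-convex.

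\smallskip
(a) \emph{Let $E\subset W$ be non-empty. If $d(z,E)\leq d(F_j,E)$, then $\pi_j(z)\subset\N_c(\pi_j(E))$. If $j'\neq j$ and $d(F_{j'},E)\leq d(F_j,E)$, then $\pi_j(F_{j'})$ and $\pi_j(\Sigma_{j'})$ lie in a bounded neighbourhood of $\pi_j(E)$.}

For the first claim, apply the inequality of Lemma~\ref{lem:proj}(i) to $z$ and a nearest point of $E$. The second follows from the first and Lemma~\ref{lem:faces}.

\smallskip
(b) \emph{If $j\notin J(D)$, then $\pi_D(F_j)$, $\pi_j(D^+)$ and $\pi_{D^+}(F_j)$ have bounded diameter.}

Geodesics between points of $F_j$ stay further than $c$ from $D$, and vice versa. So $\pi_D(F_j)$ and $\pi_j(D)$ have diameter at most $c$. Then (a) bounds $\pi_j(D^+)$. Two points of $\pi_{D^+}(F_j)$ at distance greater than $c(\lambda)$ both lie within $c(\lambda)+\kappa$ of $F_j$, hence within that distance of $\pi_j(D^+)$.

\smallskip
(c) \emph{If $j\in J(D)$ and $u\in F_j$, there is $v\in F_j\cap\N_r(D)$ at bounded distance from $\pi_D(u)$.}

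Choose $v_0\in F_j\cap\N_r(D)$. If $d(\pi_D(u),\pi_D(v_0))\leq c$, take $v=v_0$. Otherwise a geodesic from $u$ to $v_0$ passes within $c$ of $\pi_D(u)$, so some $v\in F_j$ lies within $c+\kappa=r$ of $\pi_D(u)$.

\smallskip
(d) \emph{There is a bounded $R_1$ such that each site $i\in(D^+)^\sharp$ with $d(i,D)>R_1$ belongs to $\Sigma_j$ for some $j\in J(D)$.}

Suppose that $\N_R(i)$ meets $F_j$ and $F_{j'}$ for distinct $j,j'\in J(D)$. By (c), both faces also come boundedly close to $\pi_D(i)$, so Lemma~\ref{lem:faces} bounds $d(i,D)$. Hence, if $d(i,D)$ is large, then $D^+\cap\N_R(i)$ is contained in a single $F_j$ with $j\in J(D)$, and (M2) applies.

\medskip\noindent\emph{Step 2: the measure $\mu'$.}
For a finite set $Q_j\subset\Sigma_j$ and $\eta_j\in\Omega_j$, put
$$\rho_j(\eta_j,x)=\frac{\mathbf 1[\,x_{Q_j}=(\eta_j)_{Q_j}]}{|\Omega_j|\;\mu(x_{Q_j}=(\eta_j)_{Q_j})}.$$
The denominator is non-zero by Lemma~\ref{lem:positive}. For a set of sites $Y$, let $U_j(Y)$ be the set of sites of $\Sigma_j$ within $R$ of $\pi_j(Y)$.

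Let $\psi$ be a function of finitely many letters at sites of $Y\cap I$. By (M3), the conditional expectation $\hat\psi=\E_\mu[\psi\mid x_{\Sigma_j}]$ depends only on the letters in $U_j(Y)$. If $Q_j\supset U_j(Y)$, it follows that
\begin{equation}\label{eq:one}
\E_\mu[\psi\,\rho_j(\eta_j,\cdot)]=\hat\psi(\eta_j)/|\Omega_j|,
\end{equation}
which does not depend on $Q_j$. If moreover $\diam U_j(Y)\leq L^*$, then the definition of a model gives
\begin{equation}\label{eq:two}
\sum_{\eta_j\in\Omega_j}\E_\mu[\psi\,\rho_j(\eta_j,\cdot)]=\E_\mu[\hat\psi]=\E_\mu[\psi].
\end{equation}

Now let $Y$ be a finite set of old and new sites, and $\varphi$ be a function of the letters in $Y$. We evaluate $\varphi$ by placing the letter $\eta_j$ at every site $(j,v)$. Let $J$ be a finite set of neighbours containing each $j$ which has a new site in $Y$, and set
$$Y_j=Y\cup\bigcup_{j'\in J\setminus\{j\}}\Sigma_{j'}\qquad(j\in J).$$
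The set $U_j(Y_j)$ is finite by Lemma~\ref{lem:faces}. Choose finite sets $Q_j$ with $U_j(Y_j)\subset Q_j\subset\Sigma_j$, and define
$$\E_J(\varphi)=\sum_{(\eta_j)_{j\in J}}\E_\mu\Big[\varphi\prod_{j\in J}\rho_j(\eta_j,\cdot)\Big].$$
Applying \eqref{eq:one} to one index at a time, we see that this is independent of the $Q_j$. Equation \eqref{eq:two} gives the following \textbf{deletion rule}:
\begin{quote}
\emph{if $j\in J$ has no new site in $Y$ and $\diam\pi_j(Y_j)\leq L^*-2R$, then $\E_J(\varphi)=\E_{J\setminus\{j\}}(\varphi)$.}
\end{quote}

Fix $o\in W$ and a ball centred at $o$ which contains $Y$. Let $J_0$ be the finite set of those $j$ such that $F_j$ meets this ball. Suppose $J\supsetneq J_0$, and let $j\in J$ maximize $d(o,F_j)$. Then $j\notin J_0$, and by (a) the set $\pi_j(Y_j)$ lies in a bounded neighbourhood of $\pi_j(o)$. So $j$ may be deleted. Thus $\E_J(\varphi)$ has the same value for all sufficiently large finite $J$. Call this value $\mu'(\varphi)$.

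The functional $\mu'$ is linear, positive and $G$-invariant, and takes rational values on indicator functions. If $Y\subset I$ has diameter at most $L$, choose $o$ under a site of $Y$. Then $\pi_j(Y)$ is always boundedly close to $\pi_j(o)$, so all indices can be deleted, the furthest first. This gives $\mu'(\varphi)=\E_\mu[\varphi]$. In particular $\mu'(1)=1$, so $\mu'$ defines a probability measure satisfying (i). If $Y=\{(j,v)\}$, choose $o=v$ and delete all indices other than $j$. This proves (ii). Assertion (iii) holds because $Q_j$ may be chosen to contain any given site of $\Sigma_j$.

\medskip\noindent\emph{Step 3: a screening rule for $\mu'$.}
For a $\kappa$-quasi-convex set $D$, define
$$D^\flat=\{i\in(D^+)^\sharp\mid d(i,D)\leq R_1\}\ \cup\ \{(j,v)\mid d(v,D)\leq r\}.$$
We check (M1)--(M4) with a sufficiently large bounded constant $R'$. Condition (M1) is clear, and so is (M2) for new sites. Let $i\in D^\flat$ be an old site and let $D'\supset D\cap\N_{R'}(i)$ be $\kappa$-quasi-convex. Then $d(i,D')\leq R_1$. If $j\in J(D)$ and $F_j$ meets $\N_R(i)$, then (c) shows that $j\in J(D')$. Hence $(D')^+\supset D^+\cap\N_R(i)$, and (M2) for $\mu$ gives $i\in(D')^\flat$.

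Let $\Delta$ consist of $(D^+)^\sharp$ and all new sites $(j,v)$ with $j\in J(D)$. It contains $D^\flat$. By (c), (d) and the almost sure equality of $x$ and $\eta_j$ on $\Sigma_j$, we have:
\begin{itemize}
\item[($*$)] the letter at any $i\in\Delta$ is $\mu'$-almost surely determined by the letter at a site of $D^\flat$ lying boundedly close to $\pi_D(i)$.
\end{itemize}
In particular, conditioning on $D^\flat$ is the same as conditioning on $\Delta$.

Let $Y,Y'$ be finite sets of sites with $d(\pi_D(Y),\pi_D(Y'))>R'$; we allow $Y'=\varnothing$. For each $y\in Y\cup Y'$, choose a shortest geodesic $g_y$ from $y$ to $D$. Call $j\notin J(D)$ \textbf{$Y$-active} if $F_j$ comes within $c$ of $g_y$ for some $y\in Y$. There are finitely many such $j$. Put
$$\widetilde Y=Y\cup\bigcup_{j\ Y\text{-active}}\Sigma_j,$$
and let $U$ be the set of sites of $(D^+)^\sharp$ within $R$ of $\pi_{D^+}(\widetilde Y)$. By (b), the set $U$ is finite and $\pi_D(\widetilde Y)$ lies in a bounded neighbourhood of $\pi_D(Y)$. By Lemma~\ref{lem:proj}, so do $\pi_D(\pi_{D^+}(\widetilde Y))$ and $\pi_D(U)$. Define $\widetilde Y'$ and $U'$ in the same way. As $R'$ is large, no index is both $Y$-active and $Y'$-active, and
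\begin{equation}\label{eq:far}
d\big(\pi_{D^+}(\widetilde Y),\pi_{D^+}(\widetilde Y')\big)>R.
\end{equation}

Let $V$ be a finite subset of $\Delta$ containing $U\cup U'$ and $(Y\cup Y')\cap\Delta$. Let $\varphi,\varphi',\chi$ be functions of the letters in $Y,Y',V$ respectively. Choose a large finite $J$, containing all active indices, and sets $Q_j$ as in Step~2 for the set of sites $Y\cup Y'\cup V$. Thus $\mu'(\varphi\varphi'\chi)=\E_J(\varphi\varphi'\chi)$.

We claim that all indices of $J\setminus J(D)$ which are active for neither $Y$ nor $Y'$ can be deleted. Among them, let $j$ maximize $d(D,F_j)$. It has no new site in $Y\cup Y'\cup V$. By (b), it suffices to check that each of the following projects under $\pi_j$ into a bounded neighbourhood of $\pi_j(D)$.
\begin{itemize}
\item The set $V$. This follows from (b), since $V$ lies over $\N_R(D^+)$.
\item The sets $\widetilde Y$ and $\widetilde Y'$. Each $g_y$ ends in $D$ and stays further than $c$ from $F_j$, so $\pi_j(g_y)\subset\N_c(\pi_j(D))$. Each active face comes within $c$ of some $g_y$, and Lemma~\ref{lem:faces} applies.
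\item The sets $\Sigma_{j'}$ for the remaining $j'\in J\setminus\{j\}$. These satisfy $d(D,F_{j'})\leq d(D,F_j)$, so (a) applies.
\end{itemize}
Hence $j$ can be deleted, and the claim follows by induction.

Let $\Phi$ be obtained by multiplying $\varphi$ by the factors $\rho_j$ of the $Y$-active indices and summing over their labels. Define $\Phi'$ likewise. Writing $J^0=J\cap J(D)$, we have shown that
$$\mu'(\varphi\varphi'\chi)=\sum_{(\eta_j)_{j\in J^0}}\E_\mu\Big[\Phi\,\Phi'\,\chi\prod_{j\in J^0}\rho_j(\eta_j,\cdot)\Big].$$
Fix the labels in this sum. Since $\Sigma_j\subset(D^+)^\sharp$ for $j\in J^0$, the factor $\chi\prod\rho_j$ depends only on letters in $(D^+)^\sharp$. By \eqref{eq:far} and (M4), we may therefore replace $\Phi\Phi'$ by $e(\varphi)e'(\varphi')$, where
$$e(\varphi)=\E_\mu[\Phi\mid x_{(D^+)^\sharp}],\qquad e'(\varphi')=\E_\mu[\Phi'\mid x_{(D^+)^\sharp}].$$
By (M3), and letting the labels vary again, $e(\varphi)$ is a function of the letters in $U\cup(Y\cap\Delta)$. The analogous statement holds for $e'(\varphi')$. Both are thus functions of $x_V$. As $\chi$ is arbitrary, we conclude that $\mu'$-almost surely
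$$\E_{\mu'}[\varphi\varphi'\mid x_V]=\frac{e(\varphi)}{e(1)}\cdot\frac{e'(\varphi')}{e'(1)}.$$
So $x_Y$ and $x_{Y'}$ are independent given $x_V$, and the conditional law of $x_Y$ depends only on the letters in $U\cup(Y\cap\Delta)$. Letting $V$ exhaust $\Delta$ gives (M4). Together with ($*$), it also gives (M3).
\end{proof}

\subsection{Equivariant models}

\begin{prop}\label{prop:models}
Let $Z$ be a $k$-block, and let $G<W$ stabilize $Z$ with finitely many orbits on it. Then every Markov $G$-field $\mu$ has a $G$-equivariant $K$-model over $Z$, for every $K$.
\end{prop}
\begin{proof}
If $G'<G$ has finite index and $\Omega$ is a $G'$-equivariant $K$-model, then $G\times_{G'}\Omega$ is a $G$-equivariant one, because $\mu$ is $G$-invariant. We may thus pass freely to finite index subgroups, and we assume $G<G_0$.

We use induction on $k$. If $k=0$, then $G$ is trivial and $I(\N_K(Z))$ is finite. A model exists because the marginal of $\mu$ on this set is rational.

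Let $k\geq1$. We may assume that $K\geq\kappa$, and that $G$ preserves a bipartition of $T=T_Z$ into black and white vertices. The graph $G\backslash T$ is finite, and the stabilizer $G_u$ of each vertex $u$ has finitely many orbits on the block $u$. Put $L=4K$, and let $L^*$ be given by Proposition~\ref{prop:graft}. All choices below are made for one vertex in each $G$-orbit and then transported by $G$.

For each black vertex $a$, induction provides a $G_a$-equivariant $L^*$-model $\Omega_a$ of $\mu$ over $a$. For each white vertex $b$, Proposition~\ref{prop:graft} then provides a Markov $G_b$-field $\mu_b$. Using induction again, choose a $G_b$-equivariant $L$-model $\Omega_b$ of $\mu_b$ over $b$.

Let $a$ be a neighbour of the white vertex $b$. Since $F(a,b)$ is $\kappa$-quasi-convex, any two of its points are joined by a chain in $F(a,b)$ with steps of length at most $2\kappa+1\leq L$. By Proposition~\ref{prop:graft}(ii), each $\omega\in\Omega_b$ therefore has the same letter at all sites $(a,v)$. This defines an equivariant family of maps
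$$p_{ab}\colon\Omega_b\to\Omega_a,$$
each of which has fibres of equal size. By Proposition~\ref{prop:graft}(iii), the configurations $\omega$ and $p_{ab}(\omega)$ agree at all sites of $I$ lying within $L$ of both $b$ and $F(a,b)$.

Call a family $(\omega_u)\in\prod_u\Omega_u$ \textbf{compatible} if $p_{ab}(\omega_b)=\omega_a$ for all edges of $T$. Suppose that a site $i\in I$ lies within $2K$ of two blocks $u,u'$. Then some geodesic of $Z$ from $u$ to $u'$ stays within $L$ of $i$. Following the blocks it traverses, we see that $(\omega_u)_i=(\omega_{u'})_i$. So a compatible family defines a configuration on $I(\N_K(Z))$. Each subset of $I(\N_K(Z))$ of diameter at most $K$ lies within $2K$ of a single block. In view of Proposition~\ref{prop:graft}(i), it remains to find a finite set of compatible families, with multiplicities, which is invariant under a finite index subgroup of $G$ and for which each $\omega_u$ is uniformly distributed.

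By Lemma~\ref{lem:sep}, there is a finite index normal subgroup $G'\lhd G$ such that $G'\cap G_u$ acts trivially on $\Omega_u$ for every $u$. The sets $\Omega_u$ and the maps $p_{ab}$ then descend to the finite graph $G'\backslash T$. Let $N$ be a common multiple of the numbers $|\Omega_u|$. Working in that graph and lifting to $T$, choose maps $f_u\colon\{1,\dots,N\}\to\Omega_u$ with fibres of equal size, and permutations $\theta_{ab}$ of $\{1,\dots,N\}$ such that
$$f_a\circ\theta_{ab}=p_{ab}\circ f_b.$$
These permutations exist because all fibres of $f_a$ and of $p_{ab}\circ f_b$ have size $N/|\Omega_a|$.

Let $\Omega$ be the set of functions $h$ from the vertices of $T$ to $\{1,\dots,N\}$ such that $h(a)=\theta_{ab}(h(b))$ for all edges. Since $T$ is a tree, evaluation at any vertex is a bijection from $\Omega$ to $\{1,\dots,N\}$. The group $G'$ acts on $\Omega$, and $h\mapsto(f_u(h(u)))_u$ is an equivariant map to compatible families with uniformly distributed coordinates. Hence $\Omega$ is a $G'$-equivariant $K$-model over $Z$.
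\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
Apply Proposition~\ref{prop:models} with $Z=G=W$, and push forward the uniform measure of the model.
\end{proof}

\section{Periodic apartments}

Let $\Gamma$ be a cocompact lattice of $X$. Passing to a finite index subgroup, we assume that $\Gamma$ preserves the Weyl distance $\delta\colon X\times X\to W$. A map $\sigma$ from a subset of $W$ to $X$ is an \textbf{isometry} if $\delta(\sigma(v),\sigma(w))=v\inv w$ for all $v,w$. Every isometry extends to $W$, and the apartments are the images of the isometries defined on $W$ \cite[\S5.5]{AB}. The set on which two such isometries agree is convex.

\subsection{Random apartments form a Markov field}

Let $\mathscr D$ be a set of representatives for the $\Gamma$-orbits of chambers. A \textbf{lift} over a non-empty convex set $C\subset W$ is a map $w\mapsto(g_w,y_w)$ from $C$ to $\Gamma\times\mathscr D$ such that $\sigma(w)=g_wy_w$ is an isometry. The group $\Gamma$ acts freely on lifts by left multiplication.

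As sites we take the vertices $w$ and the oriented edges $(w,ws)$ of the Cayley graph, both lying over $w$. Let $I[C]$ be the set of vertices and edges contained in $C$. A lift over $C$ gives the letter $y_w$ to $w$, and the letter $g_{w,ws}=g_w\inv g_{ws}$ to $(w,ws)$. Only finitely many letters can occur. They satisfy the following \textbf{local conditions}:
\begin{itemize}
\item on each edge, $g_{ws,w}=g_{w,ws}\inv$ and $\delta(y_w,g_{w,ws}\,y_{ws})=s$;
\item the product of the edge letters around each polygon contained in $C$ is trivial.
\end{itemize}
Conversely, a configuration on $I[C]$ satisfying these conditions comes from a lift, which is unique up to $\Gamma$. Indeed, the edge letters can be integrated because closed paths in $C$ contract across polygons. The resulting map $\sigma$ sends geodesics of $C$ to galleries of the same reduced type, so it is an isometry.

For $m\in\M(C)$, choose an edge of $C$ crossing $m$, and let $q(m)+1$ be the size of the panel containing its image under $\sigma$. This number can be read from the letter at either end of the edge. It does not depend on the edge, since two panels on one wall of an apartment are in bijection by projection. For finite convex $C$, give each configuration on $I[C]$ which satisfies the local conditions the mass
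\begin{equation}\label{eq:mass}
\Big(\sum_{y\in\mathscr D}\frac1{|\Gamma_y|}\Big)\inv\ \prod_{w\in C}\frac1{|\Gamma_{y_w}|}\ \prod_{m\in\M(C)}\frac1{q(m)},
\end{equation}
and give all other configurations mass zero.

\begin{lem}\label{lem:measure}
These masses are the marginals of a $W$-field $\mu$.
\end{lem}
\begin{proof}
They are rational and $W$-invariant, and have total mass $1$ when $C$ is a point. We must check consistency under restriction. It is enough to compare $C$ with $C'=\conv(C\cup\{ws\})$, where $w\in C$ and $ws\notin C$. The wall $m$ between $w$ and $ws$ does not cut $C$, and $\M(C')=\M(C)\cup\{m\}$.

Let $\sigma\colon C\to X$ be an isometry. Since $d(v,ws)=d(v,w)+1$ for all $v\in C$, sending $ws$ to any of the $q(m)$ other chambers of the $s$-panel of $\sigma(w)$ gives an isometry on $C\cup\{ws\}$. Each of these extends uniquely to $C'$. For each extension, the value at a new point $v$ has $|\Gamma_{y_v}|$ preimages in $\Gamma\times\mathscr D$. These numbers cancel the additional factors in \eqref{eq:mass}.
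\end{proof}

\begin{prop}\label{prop:markov}
The field $\mu$ is Markov.
\end{prop}
\begin{proof}
For a $\kappa$-quasi-convex set $D$, put $\widehat D=\conv(\N_c(D))$ and $D^\sharp=I[\widehat D]$.

Let $z\in\widehat D$ and $p\in\pi_D(z)$. Any root $\alpha$ containing $z$ contains a point $z'\in\N_c(D)$. Choose $p'\in\pi_D(z')$. Either $d(p,p')\leq c$, or a geodesic from $z$ to $z'$, which lies in $\alpha$, passes within $c$ of $p$. In both cases $\alpha$ meets $\N_c(D\cap\N_c(p))$. Hence
$$z\in\conv\big(\N_c(D\cap\N_c(p))\big).$$
This hull contains $p$ and has diameter $O(1)$. Conditions (M1) and (M2) follow.

Let $Y,Y'$ be finite sets of sites, and $E,E'$ be the sets of vertices they involve. Fix $o\in D$. Let $C\subset\widehat D$ be a finite convex set containing $o$, so large that each wall which cuts both $\{o\}\cup E\cup E'$ and $\widehat D$ also cuts $C$. Such sets exhaust $\widehat D$, so it suffices to prove (M3) and (M4) conditionally on $x_{I[C]}$, with $R=O(1)$.

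A root which meets $E$ and avoids $C$ also avoids $\widehat D$, by the choice of $C$. By Lemma~\ref{lem:proj}(i), its projection to $D$ has diameter at most $c$, and so lies in $\N_c(\pi_D(E))$. Put $C_E=\conv(C\cup E)$. Each point of $C_E\setminus C$ lies in such a root, whence
\begin{equation}\label{eq:shadow}
\pi_D(C_E\setminus C)\subset\N_c(\pi_D(E)).
\end{equation}
By \eqref{eq:mass}, the conditional probability of a configuration on $I[C_E]$, given its restriction to $I[C]$, is the product of:
\begin{itemize}
\item the indicators of the local conditions involving a point of $C_E\setminus C$;
\item the factors $|\Gamma_{y_w}|\inv$ for $w\in C_E\setminus C$;
\item the factors $q(m)\inv$ for $m\in\M(C_E)\setminus\M(C)$, each of which can be read at a point of $C_E\setminus C$.
\end{itemize}
The sites of $I[C]$ which occur here lie within $O(1)$ of both $C_E\setminus C$ and $D$. By \eqref{eq:shadow} they lie within $O(1)$ of $\pi_D(Y)$, as do the sites of $Y\cap I[C]$. This proves (M3).

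Suppose now that $d(\pi_D(Y),\pi_D(Y'))$ is large, and let $z\in\conv(C\cup E\cup E')$. If $z\notin C_E$, then $z$ lies in a root which avoids $C_E$ and therefore meets $E'$. Thus $\pi_D(z)\subset\N_c(\pi_D(E'))$. Likewise, if $z\notin C_{E'}$, then $\pi_D(z)\subset\N_c(\pi_D(E))$. These cannot both hold, so $C_E\cup C_{E'}$ is convex. The same bound on projections of roots shows that $\M(C_E)\cap\M(C_{E'})=\M(C)$. By \eqref{eq:shadow}, the sets $C_E\setminus C$ and $C_{E'}\setminus C$ are too far apart to meet a common edge or polygon. The conditional probability of a configuration on $I[C_E\cup C_{E'}]$ is therefore the product of those of its restrictions to $I[C_E]$ and $I[C_{E'}]$. This proves (M4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A finite subset of an apartment lies in $\sigma_0(C)$ for some finite convex set $C\subset W$ and some isometry $\sigma_0\colon C\to X$. Choose a lift of $\sigma_0$. Its configuration has positive mass. Let $K\geq1$ exceed the diameters of $C$ and of all polygons. By Propositions~\ref{prop:markov} and~\ref{prop:models}, the field $\mu$ has a $W$-equivariant $K$-model $\Omega$ over $W$.

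Some $\omega\in\Omega$ agrees on $I[C]$ with the chosen configuration. It satisfies all the local conditions, so it comes from a lift $\tilde\sigma$ over $W$. Translating by $\Gamma$, we arrange that the associated isometry $\sigma$ extends $\sigma_0$. The stabilizer $H$ of $\omega$ has finite index in $W$. For $h\in H$, the lifts $w\mapsto\tilde\sigma(hw)$ and $\tilde\sigma$ have the same letters. Hence there is a unique $\gamma_h\in\Gamma$ such that
$$\tilde\sigma(hw)=\gamma_h\,\tilde\sigma(w)\qquad\text{for all }w\in W.$$
By uniqueness, $h\mapsto\gamma_h$ is a homomorphism. It is injective because $\sigma$ is. Its image stabilizes the apartment $\sigma(W)$ and has finitely many orbits on it. Since apartments are isometrically embedded, this image is undistorted in the hyperbolic group $\Gamma$, hence quasi-convex.
\end{proof}

\subsection{Surface subgroups}\label{sec:surface}

We now drop the assumption that $W$ is hyperbolic. For $J\subset S$, the $J$-residues form a $\Gamma$-invariant partition of $X$ into convex sub-buildings of type $(W_J,J)$. The stabilizer of each of them is therefore a cocompact lattice of it, and is undistorted in $\Gamma$.

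\begin{proof}[Proof of Corollary~\ref{cor:parabolic}]
Apply Theorem~\ref{thm:main} to a $J$-residue. For the last assertion, pass to a torsion-free subgroup of finite index.
\end{proof}

The Euclidean case is known \cite{BB,CC}. We include a short proof which covers products and buildings that are not thick.

\begin{lem}\label{lem:eucl}
If $W$ is a cocompact reflection group of $\mathbb R^n$, then $X$ has a periodic apartment and $\Gamma$ contains $\mathbb Z^n$.
\end{lem}
\begin{proof}
Let $\tau\in W$ be a translation parallel to no wall. Word length is additive on the positive powers of $\tau$. So if $y_0,y_1,\dots$ are chambers with $\delta(y_i,y_{i+1})=\tau$, then $\delta(y_i,y_k)=\tau^{k-i}$. Two of these chambers lie in one $\Gamma$-orbit. Replacing $\tau$ by a power, we find $y\in X$ and $\gamma\in\Gamma$ with $\delta(y,\gamma y)=\tau$.

The map $\tau^k\mapsto\gamma^ky$ is an isometry. No root contains a $\langle\tau\rangle$-orbit, so each such orbit has convex hull $W$. The isometry thus has a unique extension $\sigma\colon W\to X$, and $\sigma(\tau w)=\gamma\sigma(w)$ for all $w$. The apartment $A=\sigma(W)$ is the convex hull of each of its $\langle\gamma\rangle$-orbits, and $\gamma$ has bounded displacement on $A$.

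Let $\Gamma$ act on $X\times\Gamma$ by $g(z,h)=(gz,ghg\inv)$. The pairs $(z,\gamma)$ with $z\in A$ lie in finitely many orbits. An element which takes one such pair to another commutes with $\gamma$, and therefore stabilizes $A$. So $A$ is periodic. Its stabilizer maps with finite kernel onto a finite index subgroup of $W$, and is thus virtually $\mathbb Z^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Let $\Lambda$ be the graph on $S$ in which distinct $s,t$ are adjacent when $st$ has finite order.

Assume first that $\Lambda$ has no induced cycle of length at least $4$, and that each of its cliques generates a finite group. We show by induction on $|S|$ that $\Gamma$ is virtually free. If $\Lambda$ is complete, then $\Gamma$ is finite. Otherwise, Dirac's theorem on chordal graphs gives proper subsets $S_1,S_2$ covering $S$ such that $S_0=S_1\cap S_2$ is a clique, possibly empty, and $W=W_{S_1}*_{W_{S_0}}W_{S_2}$. The residues of types $S_1$ and $S_2$ are then the vertices of a tree whose edges are the $S_0$-residues (see \cite{HP}). The group $\Gamma$ acts cocompactly on this tree. The edge stabilizers are finite, and the vertex stabilizers are virtually free by induction. Hence $\Gamma$ is virtually free.

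In the remaining case, let $J$ be the vertex set of an induced cycle of length at least $4$, or of a minimal clique generating an infinite group. Then $W_J$ is the reflection group of a compact polygon, or of a compact simplex, in $\mathbb R^n$ or $\mathbb H^n$ for some $n\geq2$ \cite[Ch.~6]{Dav}.

If the geometry is Euclidean, then Lemma~\ref{lem:eucl}, applied to a $J$-residue, shows that $\Gamma$ contains $\mathbb Z^2$. This cannot happen when $\Gamma$ is hyperbolic. If the geometry is hyperbolic, consider the plane of $\mathbb H^n$ spanned by a $2$-dimensional face of the fundamental polytope. Its $W_J$-translates form a locally finite family, so its stabilizer acts cocompactly on it. Therefore every finite index subgroup of $W_J$ contains an undistorted surface group of genus at least $2$. By Corollary~\ref{cor:parabolic}, so does $\Gamma$. If $\Gamma$ is hyperbolic, this subgroup is quasi-convex.
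\end{proof}

\end{document}
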